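\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{On Closed Surfaces in Dense Simplicial Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A graph with as many edges as vertices contains a cycle. The corresponding problem in dimension two asks how many triangles force a complex on $n$ vertices to contain a triangulation of \emph{some} closed surface, of whatever genus. Brown, Erd\H{o}s and S\'os showed that $O(n^{5/2})$ triangles suffice. Janzer, Sudakov and Tomon showed that $n^{2+o(1)}$ triangles suffice if the surface may pass through each vertex several times.

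We show that the latter bound is false for embedded surfaces: there are complexes with $\Omega(n^{7/3})$ triangles that contain no closed surface at all. More generally, if the surface may pass through each vertex at most $s\leq n$ times, then the bound $n^{2+o(1)}$ holds if and only if $s=n^{1-o(1)}$.

\section{Introduction}

One of the first facts of extremal graph theory is that a graph on $n$ vertices without a cycle has at most $n-1$ edges. A cycle can be regarded as a triangulated sphere, as a minimal homological cycle, or as a connected closed manifold. In dimension two these three notions differ, and each of them leads to an extremal problem.

The first two problems are well understood. By linear algebra, more than $\binom{n-1}{2}$ triangles force a non-zero homological $2$-cycle. Brown, Erd\H{o}s and S\'os~\cite{BES} proved that the maximum number of triangles in a complex on $n$ vertices without a triangulated sphere is $\Theta(n^{5/2})$. The order of magnitude is the same for any other \emph{fixed} closed surface, as shown by Kupavskii, Polyanskii, Tomon and Zakharov~\cite{KPTZ} in the orientable case and by Sankar~\cite{Sankar} in the non-orientable case.

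This paper is about the third problem, in which all closed surfaces are forbidden at once. It is convenient to place it in a family of problems. A \emph{pseudosurface} is a non-empty pure $2$-complex in which every edge lies in exactly two triangles. The link of a vertex of a pseudosurface is a disjoint union of cycles, which we call the \emph{sheets} at this vertex. Let $\ex_s(n)$ be the maximum number of triangles in a $2$-complex on $n$ vertices that contains no pseudosurface with at most $s$ sheets at every vertex. Then $\ex_1(n)$ is the extremal number of the family of all closed surfaces, and $\ex_n(n)$ is that of all pseudosurfaces.

Janzer, Sudakov and Tomon~\cite{JST} proved that a linear $3$-uniform hypergraph on $N$ vertices without a $2$-regular subhypergraph has at most $N^{1+o(1)}$ edges. They deduced that $n^{2+o(1)}$ triangles force an immersed closed surface; in our notation,
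\begin{equation}\label{eq:JST}
\ex_n(n)=n^{2+o(1)}.
\end{equation}
This leaves open whether the singular vertices can be avoided, that is, whether also $\ex_1(n)=n^{2+o(1)}$. The result for the sphere gives $\ex_1(n)=O(n^{5/2})$, and we know of no earlier lower bound with an exponent larger than $2$. The lower bounds for fixed surfaces do not help, since a surface on $n$ vertices can have genus of order $n^2$ \cite{JR}. The closest result is due to Dotterrer, Guth and Kahle~\cite{DGK}. For $0<\alpha<1/2$ and $\epsilon>0$ they find complexes with $n^{2+\alpha}$ triangles in which every non-zero $2$-cycle mod $2$ has $\Omega(n^{2-2\alpha-\epsilon})$ triangles. This excludes the small surfaces but not the large ones.

We answer the question in the negative:

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that $\ex_s(n)\geq c\,n^{7/3}s^{-1/3}$ for all $n\geq 3$ and $s\geq 1$. In particular, there is a $2$-complex on $n$ vertices with at least $c\,n^{7/3}$ triangles that contains no triangulation of any closed surface, orientable or not.
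\end{theorem}

Together with \eqref{eq:JST}, this determines how many sheets have to be permitted for the exponent to drop to $2$:

\begin{corollary}\label{cor:sheets}
Let $1\leq s=s(n)\leq n$. Then $\ex_s(n)=n^{2+o(1)}$ if and only if $s=n^{1-o(1)}$.
\end{corollary}

We do not determine the exact exponent of $\ex_1(n)$, which now lies between $7/3$ and $5/2$.

Our approach is modelled on the work of Gundert and Wagner~\cite{GW} on topological minors in random complexes. They produce disks from the phase transition in the common links of pairs of vertices, an idea that builds on \cite{BES}. They then show, by summing over all triangulations of a fixed surface, that this transition gives the correct threshold up to a constant factor. With independent triangles and $p$ of order $n^{-1/2}$, that sum is no longer small when the genus is unrestricted. We therefore carry out both steps in a different model, in which every triangle has a vertex whose link consists of small components.

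Let $A$, $B$ and $Z$ be disjoint sets of size $n$. For every $z\in Z$ and $u\in A\cup B$ choose $h_z(u)\in\{1,\ldots,q\}$ uniformly and independently. The \emph{random partition complex} $Y(n,q)$ is generated by the triangles
\[
\{a,b,z\}\quad\text{with } a\in A,\ b\in B,\ z\in Z \text{ and } h_z(a)=h_z(b).
\]
Its expected number of triangles is $n^3/q$. The common link of two vertices of $A$ has its phase transition when $q$ is of order $n^{2/3}$. We show that this transition governs the surfaces of all genera simultaneously:

\begin{theorem}\label{thm:threshold}
Let $c>0$ be a constant and let $q=\lceil c\,n^{2/3}\rceil$. The following statements hold asymptotically almost surely (a.a.s.), i.e., with probability $1-o(1)$ as $n\to\infty$.
\begin{enumerate}
\item[(a)] If $c\geq 34$, then $Y(n,q)$ has $\Theta(n^{7/3})$ triangles, and all closed surfaces in it can be destroyed by removing at most $n^2\log n$ of them.
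\item[(b)] If $0<\epsilon\leq 1$ and $c$ is sufficiently small in terms of $\epsilon$, then every subcomplex of $Y(n,q)$ with at least $\epsilon n^3/q$ triangles contains a triangulated sphere.
\end{enumerate}
\end{theorem}

The proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:threshold}(a) need a bound on the number of triangulated surfaces that is uniform in the genus. A bound of this kind is also the main tool of \cite{DGK}. The one we use keeps track of the number of sheets at the vertices of $Z$. We first illustrate it in the simpler setting of independent triangles. Recall that the \emph{Euler genus} of a connected closed surface $S$ is $2-\chi(S)$.

\begin{theorem}\label{thm:genus}
There is a constant $c>0$ such that for all $n\geq 3$ and $g\geq 0$ some $2$-complex on $n$ vertices with at least $c\,n^3/\sqrt{n+g}$ triangles contains no closed surface of Euler genus at most $g$.
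\end{theorem}

Up to a factor $n^{\epsilon}$, this also follows from \cite{DGK}. For $g=O(n)$ it matches the upper bound of \cite{BES} up to a constant factor. For $g$ of order $n^2$ it gives only $\Omega(n^2)$ triangles.

\section{Preliminaries}

\paragraph{Complexes and Links.}
All complexes are finite abstract simplicial complexes, and containment always means containment as a subcomplex. We write $f_2(X)$ for the number of triangles of a $2$-complex $X$. The \emph{link} $\lk_X(v)$ of a vertex $v$ is the graph whose edges are the pairs that form a triangle of $X$ together with $v$. Closed surfaces are assumed to be connected. A complex triangulates a closed surface if and only if it is a connected pseudosurface with one sheet at each vertex.

A pseudosurface is \emph{strongly connected} if any two of its triangles are joined by a sequence of triangles in which consecutive members share an edge. Triangulated closed surfaces have this property. The triangles of any pseudosurface $S$ split into classes that form strongly connected pseudosurfaces, and every sheet of such a class is a sheet of $S$. To bound $\ex_s(n)$ from below, it is therefore enough to exclude strongly connected pseudosurfaces.

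\paragraph{Tripartite Pseudosurfaces.}
From now on $A$, $B$ and $Z$ are disjoint sets of size $n$, and $K$ is the complex generated by all $n^3$ triangles with one vertex in each of them. Our examples will be subcomplexes of $K$ and so have $3n$ vertices. Since isolated vertices can be added, this affects only the constants in Theorems~\ref{thm:main} and~\ref{thm:genus}.

Let $S\subseteq K$ be a pseudosurface. A \emph{cell} of $S$ is a pair $(z,\gamma)$, where $z\in Z$ and $\gamma$ is a sheet at $z$. The cycle $\gamma$ alternates between $A$ and $B$, so its length $|\gamma|$ is at least $4$. Let $r$ be the number of cells, and let $e$ be the number of edges of $S$ between $A$ and $B$. Each of these edges lies on exactly two cells. Hence $r\geq 2$ and
\begin{equation}\label{eq:triangles}
f_2(S)=\sum_{(z,\gamma)}|\gamma|=2e\geq 4r.
\end{equation}
We put $k=e-r+1$ and call $(k,r)$ the \emph{type} of $S$. By \eqref{eq:triangles},
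\begin{equation}\label{eq:type}
f_2(S)=2(k+r-1)\qquad\text{and}\qquad 2\leq r\leq k-1.
\end{equation}

\section{On Surfaces of Bounded Genus}\label{sec:genus}

In this section we count the pseudosurfaces of a given type and deduce Theorem~\ref{thm:genus}. We cut a pseudosurface open to a polygon, whose boundary is then a closed walk that uses each of its edges twice. The relation of such walks and polygon gluings to moments of random matrices is classical, see \cite{FK,HZ}. Here we use a standard estimate for the norm of a random matrix \cite[Section~4.4]{Vershynin} to bound the number of walks.

Call a sequence $(a_1,b_1,\ldots,a_k,b_k)\in(A\times B)^k$ an \emph{even walk} of length $2k$ if the closed walk $a_1b_1\ldots a_kb_ka_1$ traverses every edge an even number of times.

\begin{lemma}\label{lem:walks}
For all $n,k\geq 1$ there are at most $n\big(36(n+k)\big)^k$ even walks of length $2k$.
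\end{lemma}

\begin{proof}
Let $M$ be an $A\times B$ matrix of independent uniform signs $\pm1$. Expanding the trace shows that the number of even walks equals $\E\tr\big((MM^T)^k\big)$. This is at most $n\,\E\|M\|^{2k}$, where $\|M\|$ is the operator norm.

By the usual volume argument, there is a set $\mathcal N$ of at most $9^n$ unit vectors in $\R^n$ such that every unit vector is within distance $1/4$ of $\mathcal N$. Take unit vectors $u_0,v_0$ with $u_0^TMv_0=\|M\|$ and approximate them by $u,v\in\mathcal N$. Then $u^TMv\geq\|M\|/2$. For fixed unit vectors $u$ and $v$ we have $\sum_{a,b}(u_av_b)^2=1$, so Hoeffding's inequality gives $\Pr[u^TMv\geq t]\leq \exp(-t^2/2)$ for $t\geq0$. By a union bound, for every $\tau\geq0$,
\[
\Pr\big[\|M\|^2\geq 36n+8\tau\big]\leq 81^n\exp\Big(-\frac{36n+8\tau}{8}\Big)\leq \exp(-\tau).
\]
Thus $\|M\|^2$ is stochastically dominated by $36n+8\xi$, where $\xi$ is exponentially distributed with mean $1$. As $\E\xi^k=k!$, Minkowski's inequality yields
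\[
\big(\E\|M\|^{2k}\big)^{1/k}\leq 36n+8(k!)^{1/k}\leq 36(n+k).\qedhere
\]
\end{proof}

For the rest of the paper let $C=64\cdot36=2304$.

\begin{lemma}\label{lem:count}
The complex $K$ contains at most $n^{r+1}\big(C(n+k)\big)^k$ strongly connected pseudosurfaces of type $(k,r)$.
\end{lemma}

\begin{proof}
Let $S$ be such a pseudosurface. Consider the multigraph whose nodes are the cells of $S$, and in which each edge of $S$ between $A$ and $B$ joins the two cells on which it lies. Two triangles that share an edge with an endpoint in $Z$ belong to the same cell. As $S$ is strongly connected, the multigraph is therefore connected. Fix a spanning tree of it.

For every cell $(z,\gamma)$ take a polygon with $|\gamma|$ sides. Label its corners by the vertices of $\gamma$ in cyclic order, and label its interior by $z$. Glue these polygons along the $r-1$ edges of the spanning tree so that the labels of the corners match, and make no other identifications. This can be done by attaching one polygon at a time along a single boundary side. The result is thus a polygon with $2e-2(r-1)=2k$ sides, divided into $r$ pieces by non-crossing diagonals.

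Number the corners of this polygon cyclically, starting at a corner with a label in $A$. Each of the $k$ edges outside the spanning tree occurs as exactly two of its sides. Hence the labels of the corners form an even walk of length $2k$.

The set of diagonals, the even walk and the labels of the $r$ pieces determine $S$. Indeed, each triangle of $S$ consists of the label of a piece and the labels of the two ends of a side of that piece. A convex $2k$-gon has at most $4^{2k}$ triangulations, each with fewer than $2k$ diagonals, and every set of non-crossing diagonals is contained in one of them. So there are at most $4^{2k}2^{2k}=64^k$ choices for the diagonals. There are at most $n^r$ choices for the labels of the pieces, and Lemma~\ref{lem:walks} bounds the number of walks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Keep each triangle of $K$ independently with probability
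\[
p=\big(2C(3n+g)\big)^{-1/2}.
\]
Let $S\subseteq K$ be a closed surface of type $(k,r)$ and Euler genus at most $g$, with $v$ vertices in $A\cup B$. It has $v+r$ vertices, $3e$ edges and $2e$ triangles, so $\chi(S)=v+r-e$. Hence $k=v+1-\chi(S)\leq 2n+g$, and so $C(n+k)p^2\leq1/2$. Also $np^2\leq 1/2$. By Lemma~\ref{lem:count} and \eqref{eq:type}, the expected number of such surfaces that are kept is at most
\[
\sum_{r\geq2}\ \sum_{k=3}^{2n+g} n^{r+1}\big(C(n+k)\big)^kp^{2(k+r-1)}
\leq \frac{n}{p^2}\sum_{r\geq 2}(np^2)^r\sum_{k\geq 3}2^{-k}\leq 2n^3p^2.
\]
Remove one triangle from each of them. Since $p\leq 1/4$, the expected number of remaining triangles is at least $n^3p-2n^3p^2\geq n^3p/2$.
\end{proof}

\section{The Lower Bound for Closed Surface Containment}\label{sec:lower}

We now prove Theorem~\ref{thm:main}. In the previous proof, the genus was only used to bound the parameter $k$. In the random partition complex a bound on $k$ comes from the structure of the links instead, and it applies to surfaces of every genus.

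\paragraph{Basic Set-Up.}
Let $Y=Y(n,q)$ and $m=n/q$, and assume that $m\geq1$. For $z\in Z$ we call the sets $h_z^{-1}(i)\subseteq A\cup B$ the \emph{blocks} of $z$. The link of $z$ is a disjoint union of complete bipartite graphs, one on each block. Call a block \emph{small} if it has at most $6m$ vertices. Let $Y'\subseteq Y$ be generated by those triangles $\{a,b,z\}$ for which $a$ and $b$ lie in a common small block of $z$.

\begin{lemma}\label{lem:size}
We have $\E f_2(Y')\geq n^2m/2$.
\end{lemma}

\begin{proof}
A triangle $\{a,b,z\}$ of $K$ lies in $Y$ with probability $1/q$. Given this, the expected number of further vertices in the block of $z$ containing $a$ and $b$ is $(2n-2)/q\leq 2m$. By Markov's inequality, with conditional probability at least $1/2$ the block has at most $4m+2\leq 6m$ vertices. So $\E f_2(Y')\geq n^3/(2q)$.
\end{proof}

\paragraph{The Main Idea.}
A sheet is connected, so a sheet at $z$ cannot leave a block of $z$. A surface can therefore use only one of the $q$ blocks of each vertex $z$, whereas a general pseudosurface can use all of them.

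\begin{lemma}\label{lem:idea}
Let $S\subseteq K$ be a pseudosurface of type $(k,r)$ with at most $s$ sheets at every vertex.
\begin{enumerate}
\item[(i)] If $S\subseteq Y'$, then $r\leq sn$ and $k\leq 3msn$.
\item[(ii)] $\Pr[S\subseteq Y]=q^{2-r-2k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The triangles of a cell $(z,\gamma)$ all lie in $Y$ if and only if $h_z$ is constant on the vertices of $\gamma$. If they lie in $Y'$, then $\gamma$ is contained in a small block, and so $|\gamma|\leq6m$. There are at most $s$ cells for each $z$. Hence $r\leq sn$, and \eqref{eq:triangles} gives $k\leq e\leq 3mr\leq 3msn$. This proves (i).

The function $h_z$ is constant on $\gamma$ with probability $q^{1-|\gamma|}$. Different sheets at the same vertex are vertex-disjoint, so different cells involve disjoint sets of the variables $h_z(u)$. By independence, \eqref{eq:triangles} and \eqref{eq:type},
\[
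\Pr[S\subseteq Y]=\prod_{(z,\gamma)}q^{1-|\gamma|}=q^{r-2(k+r-1)}=q^{2-r-2k}.\qedhere
\]
\end{proof}

\paragraph{The Expected Number of Pseudosurfaces.}
The probability in (ii) is larger by a factor $q^r$ than it would be for independent triangles of the same density. This loss matters most for surfaces with many short sheets, whereas the count in Lemma~\ref{lem:count} is largest for surfaces with long sheets. Both extremes turn out to be controlled by the same condition on $q$.

\begin{proposition}\label{prop:moment}
Let $s\geq1$ and $q\geq 34\,s^{1/3}n^{2/3}$, and suppose that $m\geq10^5$. Then the expected number of strongly connected pseudosurfaces in $Y'$ with at most $s$ sheets at every vertex is at most $5000\,n^2$.
\end{proposition}

\begin{proof}
Since $34^3\geq16C$, the assumption on $q$ implies
\begin{equation}\label{eq:subcritical}
\frac{8Csnm}{q^2}=\frac{8Csn^2}{q^3}\leq\frac12.
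\end{equation}
By Lemma~\ref{lem:count} and Lemma~\ref{lem:idea}(ii), the pseudosurfaces of type $(k,r)$ contribute at most
\[
T(k,r):=n^{r+1}\big(C(n+k)\big)^kq^{2-r-2k}=nq^2\,m^r\Big(\frac{C(n+k)}{q^2}\Big)^{k}
\]
to the expectation. By \eqref{eq:type} and Lemma~\ref{lem:idea}(i), we only have to sum over
\[
3\leq k\leq 3msn\qquad\text{and}\qquad 2\leq r\leq\min\{k-1,sn\}.
\]
We split this range into two parts.

\medskip\noindent\emph{The case $k\leq n$.}
Let $x=2Cnm/q^2=2Cn^2/q^3$. By \eqref{eq:subcritical} we have $x\leq1/8$. Using $r\leq k-1$ and $n+k\leq 2n$, we get
\[
T(k,r)\leq \frac{nq^2}{m}\,x^k=q^3x^k.
\]
There are fewer than $k$ values of $r$ for each $k$, so these terms add up to at most
\[
q^3\sum_{k\geq3}kx^k\leq q^3x=2Cn^2.
\]

\medskip\noindent\emph{The case $k>n$.}
We claim that
\begin{equation}\label{eq:claim}
(n+k)\,m^{r/k}\leq 8snm.
\end{equation}
Let $\kappa=k/(sn)$, so that $\kappa\leq 3m$. If $\kappa\leq1$, then $n+k\leq2sn$ and $m^{r/k}\leq m$, and \eqref{eq:claim} follows. If $\kappa\geq1$, we use $r\leq sn$ to obtain
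\[
(n+k)\,m^{r/k}\leq 2sn\cdot\kappa\, m^{1/\kappa}.
\]
The logarithm of $\kappa\,m^{1/\kappa}$ has derivative $(\kappa-\ln m)/\kappa^2$, which changes sign only from negative to positive. Hence the maximum of $\kappa\,m^{1/\kappa}$ on the interval $[1,3m]$ is attained at an endpoint. The values at the endpoints are $m$ and $3m\cdot m^{1/(3m)}\leq4m$. This proves \eqref{eq:claim}.

From \eqref{eq:claim} and \eqref{eq:subcritical} we get $T(k,r)\leq nq^22^{-k}$. As $q\leq n$ and $n\geq m\geq10^5$, these terms add up to at most
\[
n^3\sum_{k>n}k2^{-k}=n^3(n+2)2^{-n}\leq1.
\]

In total, the expectation is at most $2Cn^2+1\leq5000\,n^2$.
\end{proof}

\paragraph{Proof of the Lower Bound.}
It remains to choose $q$ and to remove the few pseudosurfaces that occur.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q=\lceil34\,s^{1/3}n^{2/3}\rceil$. Then $m=n/q\geq (n/s)^{1/3}/35$, so it suffices to show that $\ex_s(3n)\geq10^{-5}n^2m$.

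Suppose first that $m<10^5$. Identify each of $A$, $B$ and $Z$ with $\mathbb Z/n\mathbb Z$ and take the $n^2$ triangles with $a+b+z=0$. No two of them share an edge, so they contain no pseudosurface.

Now let $m\geq10^5$. From every strongly connected pseudosurface in $Y'$ with at most $s$ sheets at each vertex, remove one triangle. The remaining complex contains no pseudosurface with at most $s$ sheets at each vertex. By Lemma~\ref{lem:size} and Proposition~\ref{prop:moment}, its expected number of triangles is at least
\[
n^2m/2-5000\,n^2\geq n^2m/4,
\]
and some outcome has at least this many.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sheets}]
By Theorem~\ref{thm:main} we have $\ex_s(n)\geq cn^2(n/s)^{1/3}$. So $\ex_s(n)=n^{2+o(1)}$ forces $s=n^{1-o(1)}$.

Conversely, let $s=n^{1-o(1)}$ and consider a complex that attains $\ex_s(n)$. A pseudosurface on at most $s$ vertices has at most $s$ sheets at each vertex. By \eqref{eq:JST}, every set of $s$ vertices therefore spans at most $s^{2+o(1)}$ triangles. Averaging over these sets gives
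\[
cn^2\leq\ex_s(n)\leq s^{2+o(1)}\tbinom n3\big/\tbinom s3=n^{2+o(1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(a)]
Here $m=\Theta(n^{1/3})$. By Chernoff's inequality and a union bound over the $nq$ blocks, a.a.s.\ every block has between $m/2$ and $2m$ vertices in each of $A$ and $B$. In this case $Y'=Y$ and $f_2(Y)=\Theta(nqm^2)=\Theta(n^{7/3})$. By Proposition~\ref{prop:moment} with $s=1$ and Markov's inequality, $Y'$ a.a.s.\ contains at most $n^2\log n$ closed surfaces. We remove one triangle from each.
\end{proof}

\section{The Upper Bound for Random Partition Complexes}\label{sec:upper}

We finally prove Theorem~\ref{thm:threshold}(b). It shows that once $q/n^{2/3}$ is a small constant, almost all triangles have to be removed in order to destroy the surfaces. This section is not needed for Theorem~\ref{thm:main}.

\paragraph{Common Links.}
For $X\subseteq Y$ and distinct $a,a'\in A$, let $G_{a,a'}=\lk_X(a)\cap\lk_X(a')$, a bipartite graph between $B$ and $Z$. As observed in \cite{BES}, coning a cycle of $G_{a,a'}$ to both $a$ and $a'$ gives a triangulated sphere in $X$. Every vertex of $Z$ that lies on an edge of $G_{a,a'}$ belongs to the set
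\[
Z_{a,a'}=\{z\in Z: h_z(a)=h_z(a')\},
\]
whose size is binomially distributed with mean $m$.

For $X=Y$, and given $Z_{a,a'}$, the graph $G_{a,a'}$ is a binomial random bipartite graph between $Z_{a,a'}$ and $B$ with edge probability $1/q$. Its phase transition occurs when $mn/q^2=n^2/q^3$ is close to $1$. This graph plays the part that $G(n-2,p^2)$ plays in \cite{GW}. To treat arbitrary dense subcomplexes of $Y$, we use the following case of a theorem of Haxell, Kohayakawa and {\L}uczak; see also \cite{Furedi}.

\begin{theorem}[\cite{HKL}]\label{thm:HKL}
For every $\eta>0$ there is $D>0$ such that for $p\geq DN^{-2/3}$ a.a.s.\ every subgraph of $G(N,p)$ without a $4$-cycle has at most $\eta pN^2$ edges.
\end{theorem}

\paragraph{Proof of the Upper Bound.}
We count the $4$-cycles in the links of the vertices of $B$ in two ways.

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(b)]
Let $\eta=\epsilon^2/20$, take $D$ from Theorem~\ref{thm:HKL}, and let $c\leq 1/(2D)$. For $b\in B$ let $\mu_b$ be the maximum number of edges in a subgraph of $\lk_Y(b)$ without a $4$-cycle. Let $R$ be the number of choices of a pair $\{a,a'\}\subseteq A$, a vertex $b\in B$ and three vertices $z\in Z$ such that $h_z(a)=h_z(a')=h_z(b)$ for all three. We first check that a.a.s.
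\begin{equation}\label{eq:typical}
\sum_{b\in B}\mu_b\leq5\eta n^2m,\qquad R\leq \tfrac13n^2m,\qquad |Z_{a,a'}|\leq2m\ \text{ for all }a\neq a'.
\end{equation}
The link $\lk_Y(b)$ is a binomial random bipartite graph between $A$ and $Z$ with edge probability $1/q$, so it can be regarded as a subgraph of $G(2n,1/q)$. By Theorem~\ref{thm:HKL}, the event $\mu_b>4\eta nm$ has probability $o(1)$. The number of edges of $\lk_Y(b)$ has second moment $O(n^2m^2)$. By the Cauchy--Schwarz inequality, the vertices $b$ for which this event occurs therefore contribute $o(n^2m)$ to the expectation of $\sum_b\mu_b$. The first statement now follows from Markov's inequality. So does the second, since $\E R\leq n^6q^{-6}=O(n^2)$. The third follows from Chernoff's inequality and a union bound.

Assume \eqref{eq:typical}, and let $X\subseteq Y$ have at least $\epsilon n^3/q=\epsilon n^2m$ triangles. Let $Q$ be the total number of $4$-cycles in the graphs $\lk_X(b)$, $b\in B$. These graphs have $f_2(X)$ edges in total. Keep each of these edges independently with probability $\rho=\epsilon/2$, and then delete one edge from every surviving $4$-cycle. Taking expectations, we find
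\[
\rho\,\epsilon n^2m-\rho^4Q\leq\sum_{b\in B}\mu_b\leq \frac{\epsilon^2}{4}n^2m.
\]
Hence $Q\geq4\epsilon^{-2}n^2m\geq 4n^2m$.

On the other hand, if $d_{a,a'}(b)$ denotes the degree of $b$ in $G_{a,a'}$, then
\[
Q=\sum_{\{a,a'\}}\ \sum_{b\in B}\binom{d_{a,a'}(b)}{2}.
\]
Suppose that $X$ contains no triangulated sphere. Then every $G_{a,a'}$ is a forest. If $\beta$ vertices of $B$ have degree $2$ in it, then together with $Z_{a,a'}$ they span a forest with $2\beta$ edges and $\beta+|Z_{a,a'}|$ vertices. Thus $\beta\leq|Z_{a,a'}|\leq 2m$, and the terms with $d_{a,a'}(b)=2$ contribute at most $\binom n2\cdot2m\leq n^2m$ to $Q$. Since $\binom d2\leq3\binom d3$ for $d\geq3$, the other terms contribute at most $3R\leq n^2m$. So $Q\leq2n^2m$, a contradiction.
\end{proof}

\paragraph{Concluding Remarks.}
We have shown that excluding all closed surfaces is a different extremal problem from excluding all pseudosurfaces or all homological cycles. Its extremal number satisfies
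\[
\Omega(n^{7/3})\leq\ex_1(n)\leq O(n^{5/2}).
\]
The true exponent remains open, and we do not even know whether $\ex_1(n)=o(n^{5/2})$. By Theorem~\ref{thm:genus}, a proof of this would have to produce surfaces whose genus grows faster than linearly in $n$.

In the proof of Proposition~\ref{prop:moment} for $s=1$, the condition that $q$ be at least of order $n^{2/3}$ arises twice: once from the surfaces whose cells have length $4$, and once from those whose cells fill a constant fraction of a block. Moreover, the bound $n^{7/3}s^{-1/3}$ has the correct exponent at $s=n$, by \eqref{eq:JST}. This leads us to ask whether $\ex_s(n)=n^{7/3+o(1)}s^{-1/3}$ holds throughout the range $1\leq s\leq n$.

\end{document}
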